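\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}{Example}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\M{\mathbf{M}}
\def\y{\mathbf{y}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cX{\mathcal{X}}
\def\dist{\mathrm{dist}}
\def\poly{\mathrm{poly}}

\begin{document}
\title{Learning intersections of linearly independent halfspaces from moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S\subset\R^n$ be an intersection of $k\le n$ halfspaces whose unit normals form a matrix with least singular value $\sigma$. We show that $S$ can be learned to error $\varepsilon$ from Gaussian examples in time polynomial in $n$, $1/\sigma$ and $1/\varepsilon$, with an exponent independent of $k$. In particular the problem has polynomial smoothed complexity for all $k\le n$. The result extends to every isotropic log-concave density that can be evaluated, and to an unknown Gaussian observed only inside $S$. Under a similar rank condition, linear regression with self-selection is also solved in polynomial time. Stokes' theorem is used to find the vector fields tangent to the facets in the kernel of a matrix of moments of bounded order.
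\end{abstract}

\section{Introduction}

We consider the problem of learning an intersection of $k$ halfspaces in $\R^n$ from random examples, drawn from a Gaussian or log-concave distribution. It goes back to Baum \cite{Baum} and to Blum and Kannan \cite{BK}, and its main question is whether the running time can be polynomial in $n$, in the accuracy $1/\varepsilon$ and in $k$ simultaneously. We give a positive answer whenever the normals are linearly independent with polynomially bounded condition number. For $k\le n$ this covers every instance after an inverse polynomial random perturbation, so it settles the question for such $k$ in the smoothed model of Spielman and Teng \cite{ST}. We prove nothing about linearly dependent normals, and in particular nothing for $k>n$.

For Gaussian examples the known bounds are quasi-polynomial. Polynomial regression takes time $n^{\tilde O(\log k/\varepsilon^2)}$ \cite{KOS,PSW}, and Vempala's algorithm \cite{V1} takes
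\[\poly(n,k,1/\varepsilon)+n\cdot\min\{k^{O(\log k/\varepsilon^4)},(k/\varepsilon)^{O(k)}\}.\]
The exponent $O(\log(k/\varepsilon))$ was recently reached in a model with positive and unlabeled examples \cite{DIKM}. For log-concave distributions see \cite{KLT,V2,DKM}, where the density need not be known. These results make no assumption on the rank, but to our knowledge none becomes polynomial in $k$ when one is made. Full rank is known to help when the label is a \emph{sum} of functions of linear forms \cite{JSA}, when the thresholds are high \cite{GP}, and when the problem reduces to independent components, as for the uniform measure on a parallelepiped or a simplex \cite{FJK,AGR}. A Gaussian restricted to a general polyhedron has none of these properties.

Our starting point is an idea of Lasserre and Putinar \cite{LP}. If a polynomial vanishes on the boundary of a set, then Stokes' formula has no boundary term, and the coefficients of the polynomial lie in the kernel of a matrix of moments. For $k$ facets this polynomial has degree $k$, and the matrix has $\binom{n+k}{k}$ columns. We take the vector field in Stokes' formula as the unknown instead. For independent normals there are \emph{affine} fields tangent to all facets at once, and the equations of the facets are their common eigenvectors. Moments of order nine detect these fields, whatever the value of $k$.

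Several other ingredients have precedents. The differential equations that we use underlie the computation of Gaussian orthant probabilities in \cite{KT}, where the orthant is given. Kayal \cite{Kayal} recovers a hidden change of variables in a polynomial from its Lie algebra of symmetries. Integrating the label against derivatives of the density is the score function method of \cite{JSA}, and our last step is a variant of Jennrich's simultaneous diagonalization \cite{LRA}. An unknown exponential density is absorbed into the linear system as in \cite{BJL}.

In Section 2 we recover the hyperplanes of an arbitrary function of $k$ linear threshold units, which may carry Gaussian noise of unknown covariance. Every unit whose offset has a non-negligible effect on the mean label is found. In Section 3 we deduce the learning theorem, together with a polynomial time algorithm for regression under self-selection with regressors of full rank. Section 4 contains two planar examples.

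\section{Main result}

All quantities in a statement are controlled by one parameter $K\ge\max(n,2)$, which is given to the algorithm. We write $s\lesssim t$ if $s\le K^Ct$ for an absolute constant $C$, and $O^*(t)$ for a quantity of norm $\lesssim t$. The norm $|\cdot|$ is Euclidean, also for matrices. An affine function on $\R^n$ is identified with its column of coefficients in $\R^{n+1}$. We count arithmetic operations on real numbers, and treat the spectral decomposition of a symmetric matrix as a polynomial time primitive.

Let $\cA_r$ be the span of the differential operators $x^\alpha\partial^\beta$ of total degree at most $r$ in $x$ and $\partial$, with these operators as an orthonormal basis. The formal adjoint of $L\in\cA_r$ is denoted by $L^\dagger$.

\subsection{General framework}

Let $\ell_i(x)=\langle a_i,x\rangle+b_i$, $1\le i\le k$, where the $a_i$ are unit vectors, and let $\sigma$ be the minimum of $|\sum_ic_ia_i|$ over unit vectors $c\in\R^k$. Let $F:\{0,1\}^k\to\R$ be arbitrary, and let $\xi$ be a centered Gaussian vector in $\R^k$ with covariance $\Sigma$, possibly zero. Put
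\begin{equation}\label{f}
f(x)=\E\,F\big(1_{\ell_1(x)+\xi_1\ge0},\ldots,1_{\ell_k(x)+\xi_k\ge0}\big).
\end{equation}
The indicator function of a polyhedron is the case where $\Sigma=0$ and $F$ is the product of its arguments. Throughout this section we assume that
\begin{equation}\label{bounds}
\sigma\ge1/K,\qquad |b_i|\le K,\qquad|\Sigma|\le K.
\end{equation}

Let $a_{k+1},\ldots,a_n$ be an orthonormal basis of the orthogonal complement of $a_1,\ldots,a_k$. Put $\ell_j=\langle a_j,\cdot\rangle$ for $j>k$ and $\ell_0=1$, and extend $\Sigma$ by zeros. Let $v_1,\ldots,v_n\in\R^n$ be the basis dual to $a_1,\ldots,a_n$, and $u_0,\ldots,u_n\in\R^{n+1}$ the basis dual to $\ell_0,\ldots,\ell_n$. By (\ref{bounds}) all these vectors have norm $\lesssim1$. For $1\le j\le n$ define
\[D_j=\langle v_j,\nabla\rangle,\qquad Y_j=\ell_j+\sum_l\Sigma_{jl}D_l,\qquad E_j=Y_jD_j.\]

\begin{lemma}\label{stokes}
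In the sense of distributions, $E_jf=0$ for $1\le j\le n$, and $D_jf=0$ for $j>k$.
\end{lemma}
\begin{proof}
Since $D_j\ell_i=\delta_{ij}$, the second assertion is clear. Let $f_0$ be the function (\ref{f}) with $\xi=0$. It is constant on each cell $\Omega$ cut out by the hyperplanes $\{\ell_i=0\}$. The component of the field $\ell_jv_j$ along $a_i$ is $\delta_{ij}\ell_j$, which vanishes on $\{\ell_i=0\}$. So for a test function $\psi$ Stokes' formula gives
\[\int_\Omega\mathrm{div}(\psi\,\ell_jv_j)\,dx=\int_{\partial\Omega}\psi\,\langle\ell_jv_j,\vec n\rangle=0,\]
and therefore $\ell_jD_jf_0=0$.

Now $f=Gf_0$, where $Gu(x)=\E\,u(x+\sum_i\xi_iv_i)$. The convolution $G$ acts on tempered distributions and commutes with $D_j$. Gaussian integration by parts gives $G(\ell_ju)=Y_jGu$. Hence $E_jf=G(\ell_jD_jf_0)=0$.
\end{proof}

A \emph{weight} is a function $\rho\ge0$ of class $C^9$ such that $L\rho$ is integrable for every $L\in\cA_9$. Fix a weight and define
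\[\Lambda(L)=\int f\,L^\dagger\rho\,dx,\qquad L\in\cA_9.\]
The numbers $y_{\alpha\beta}=\Lambda(x^\alpha\partial^\beta)$ form the vector $\y$ of \emph{moments of order at most nine}. For the standard Gaussian weight they are linear combinations of the power moments of $f\rho$ up to order nine. As $f$ is bounded, cutting off and mollifying $\rho$ shows that
\begin{equation}\label{vanish}
L\in\cA_9,\quad Lf=0\qquad\Longrightarrow\qquad\Lambda(L)=0.
\end{equation}
Changing $b_i$ amounts to translating $f$ along $v_i$, so that
\[\omega_i:=\Lambda(D_i)=\frac{\partial}{\partial b_i}\int f\rho\,dx,\qquad1\le i\le k.\]
For a polyhedron, $\omega_i$ is the weighted area of the $i$-th facet. We call the index $i$ \emph{visible} if $|\omega_i|\ge1/K$.

Let $\cD\subset\cA_2$ be the span of the operators $\partial_s$, $x_r\partial_s$ and $\partial_r\partial_s$. It contains all $D_j$ and $E_j$. An operator $L\in\cD$ maps affine functions to affine functions, and we denote the matrix of this map by $T_L$. In particular
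\begin{equation}\label{TE}
T_{E_j}=\ell_ju_j^T,\qquad T_{D_j}=\ell_0u_j^T.
\end{equation}
The moment matrix $\M(\y)$ has its columns indexed by the basis of $\cD$ and its rows by the basis of $\cA_7$, and is defined by
\[\M(\y)L=\big(\Lambda(x^\alpha\partial^\beta L)\big)_{\alpha,\beta},\qquad L\in\cD.\]
Its entries are known linear combinations of the moments. By Lemma \ref{stokes} and (\ref{vanish}),
\begin{equation}\label{kernel}
\M(\y)E_j=0\quad(1\le j\le n),\qquad\M(\y)D_j=0\quad(j>k).
\end{equation}
Conversely, a visible $\ell_i$ is nearly an eigenvector of every operator that is nearly in the kernel.

\begin{lemma}\label{converse}
For every $L\in\cD$ and every visible index $i$ there is $\lambda\in\R$ such that
\[|T_L\ell_i-\lambda\ell_i|\lesssim|\M(\y)L|.\]
\end{lemma}
\begin{proof}
Write
\[L=\sum_{l=1}^nU_{l0}D_l+\sum_{l,m=1}^nU_{lm}Y_mD_l+\sum_{l,m=1}^nQ_{lm}D_lD_m.\]
Then $T_L\ell_i=\sum_{j=0}^nU_{ij}\ell_j$, and it suffices to bound $U_{ij}$ for $j\ne i$.

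We have $[D_l,Y_m]=\delta_{lm}$ and, since $\Sigma$ is symmetric, $[Y_l,Y_m]=0$. Therefore
\[E_jD_l=D_l(E_j-\delta_{jl}),\qquad E_jY_m=Y_m(E_j+\delta_{jm}).\]
By Lemma \ref{stokes} the distributions $D_lf$, $Y_mD_lf$ and $D_lD_mf$ are joint eigenvectors of $(E_1,\ldots,E_n)$, or zero. Their vectors of eigenvalues are, respectively,
\[-e_l,\qquad e_m-e_l,\qquad-e_l-e_m,\]
where $e_1,\ldots,e_n$ is the standard basis.

Let $j\ge1$ and $j\ne i$. The polynomial $(t_j+1)t_jt_i$ vanishes at all these vectors except $e_j-e_i$, where it equals $-2$. Moreover $D_jY_jD_if=(E_j+1)D_if=D_if$. Hence
\begin{equation}\label{iso1}
D_j(E_j+1)E_jE_i\,Lf=-2U_{ij}\,D_if.
\end{equation}
Similarly, with $s=\sum_lt_l$, the polynomial $s(s+2)t_i$ vanishes at all of them except $-e_i$, where it equals $1$. With $E=\sum_lE_l$ this gives
\begin{equation}\label{iso2}
E(E+2)E_i\,Lf=U_{i0}\,D_if.
\end{equation}
So for each $j\ne i$ there is $R\in\cA_7$, with $|R|\lesssim1$, such that $(RL-U_{ij}D_i)f=0$. By (\ref{vanish}),
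\[|U_{ij}\,\omega_i|=|\Lambda(RL)|\le|R|\,|\M(\y)L|,\]
and $|\omega_i|\ge1/K$.
\end{proof}

The numbers $|\omega_i|$ may fill the whole range between $0$ and $1/K$, so we cannot count on a gap in the singular values of $\M(\y)$. The matrices $T_L$ are also not normal. The procedure below is arranged so that neither fact matters.

\begin{thm}\label{main}
There are an absolute constant $C$ and a randomized algorithm with the following property. Let $f$ satisfy (\ref{f}) and (\ref{bounds}). Given its moments of order at most nine within error $K^{-C}$, the algorithm performs $K^{O(1)}$ operations and returns at most $k$ affine functions, such that:
\begin{enumerate}
\item[(i)] each of them is within distance $1/K$ of some $\pm\ell_j$, $1\le j\le k$;
\item[(ii)] with probability at least $0.99$, for every visible $i$ one of them is within distance $1/K$ of $\ell_i$ or $-\ell_i$.
\end{enumerate}
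It needs no knowledge of $k$, $F$ or $\Sigma$.
\end{thm}
\begin{proof}
For a matrix $B$ and $s>0$, let $\ker_sB$ be the span of the eigenvectors of $B^TB$ with eigenvalue at most $s^2$. Then
\begin{equation}\label{kers}
|Bz|\le s|z|\ \text{ for }z\in\ker_sB,\qquad\dist(z,\ker_sB)\le|Bz|/s\ \text{ for all }z.
\end{equation}
Let $\tau=K^{-C_0}$, where $C_0$ is a large absolute constant. The implied constants below do not depend on $C_0$. Choose $C$ so that the matrix $\widehat\M$ built from the given moments satisfies $|\widehat\M-\M(\y)|\le\tau^4$.

\medskip\noindent\emph{The tangent fields.} Compute $\cK=\ker_{\tau^2}\widehat\M$. A unit vector $L\in\cK$ has $|\M(\y)L|\le2\tau^2$, so Lemma \ref{converse} gives
\begin{equation}\label{eig}
T_L\ell_i=\lambda_i(L)\,\ell_i+O^*(\tau^2)\qquad\text{for visible }i.
\end{equation}
By (\ref{kers}), the operators in (\ref{kernel}) are at distance $\lesssim\tau^2$ from $\cK$.

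\medskip\noindent\emph{Their common eigenvectors.} Let $L_1,\ldots,L_r$ be an orthonormal basis of $\cK$. On symmetric matrices of size $n+1$ consider the linear map
\[\mathbf NX=\big(T_{L_s}X-XT_{L_s}^T\big)_{s\le r},\]
and compute $\cX=\ker_\tau\mathbf N$. By (\ref{eig}) we have $|\mathbf N(\ell_i\ell_i^T)|\lesssim\tau^2$ for visible $i$. Hence
\begin{equation}\label{inX}
\dist(\ell_i\ell_i^T,\cX)\lesssim\tau\qquad\text{for visible }i.
\end{equation}
Let $X\in\cX$. The Cauchy--Schwarz inequality gives $|T_LX-XT_L^T|\le\tau|L||X|$ for $L\in\cK$. So $|T_LX-XT_L^T|\lesssim\tau|X|$ for the operators in (\ref{kernel}). By (\ref{TE}), for $j\ge1$ and $l\ne j$,
\[u_j^T(T_{E_j}X-XT_{E_j}^T)u_l=u_j^TXu_l,\qquad u_0^T(T_{D_j}X-XT_{D_j}^T)u_j=u_j^TXu_j.\]
The numbers $u_j^TXu_l$ are the coordinates of $X$ in the basis $\ell_j\ell_l^T$. With $c_j(X)=u_j^TXu_j$ we conclude that
\begin{equation}\label{diag}
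X=\sum_{j=0}^kc_j(X)\,\ell_j\ell_j^T+O^*(\tau|X|)\qquad\text{for all }X\in\cX.
\end{equation}

\medskip\noindent\emph{A random pencil.} Draw two independent standard Gaussian vectors $X,X'$ of $\cX$, and put $c_j=c_j(X)$ and $c_j'=c_j(X')$. On $\cX$ the functional $c_j(\cdot)$ is the inner product with some $Z_j\in\cX$, and $|Z_j|\lesssim1$.

Let $i$ be visible, and let $P_i$ be the projection of $\ell_i\ell_i^T$ on $\cX$. By (\ref{inX}), $\langle Z_j,P_i\rangle=\delta_{ij}+O^*(\tau)$. In particular $|Z_i|\gtrsim1$. Suppose that $j\ne i$ and $|Z_j|\ge\sqrt\tau$. The component of $Z_i$ orthogonal to $Z_j$ is $W=Z_i-\theta Z_j$, with $|\theta|\lesssim\tau^{-1/2}$. Thus $\langle W,P_i\rangle=1+O^*(\sqrt\tau)$ and $|W|\gtrsim1$. Now $c_ic_j'-c_i'c_j$ is distributed as $|W||Z_j|$ times the determinant of a $2\times2$ standard Gaussian matrix, whose density is $\frac12e^{-|s|}$. By a union bound, with probability at least $0.99$,
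\[|X|,|X'|\lesssim1,\qquad|c_i|\gtrsim1,\qquad|c_ic_j'-c_i'c_j|\gtrsim|Z_j|\]
for all visible $i$ and all such $j$. Assume this event, and put $t_i=c_i'/c_i$. Then $|t_i|\lesssim1$. Since $|c_j|\lesssim|Z_j|$, we obtain, whatever the size of $Z_j$,
\begin{equation}\label{sep}
|c_j|\lesssim|c_j'-t_ic_j|+\sqrt\tau\qquad(0\le j\le k,\ j\ne i).
\end{equation}

For every $t\in\tau\mathbb Z$ with $|t|\le1/\tau$, the algorithm computes the orthogonal projection $\Pi_t$ on $\ker_{\sqrt\tau}(X'-tX)$. If $X\Pi_t\ne0$, it records a longest column of $X\Pi_t$, scaled to a unit vector $p_t$.

Take a grid point with $|t-t_i|\le\tau$. By (\ref{diag}),
\begin{equation}\label{pencil}
X'-tX=\sum_{j\ne i}(c_j'-t_ic_j)\,\ell_j\ell_j^T+O^*(\tau).
\end{equation}
Multiplying by $u_j^T$ on the left and by $\Pi_t$ on the right gives $|c_j'-t_ic_j|\,|\Pi_t\ell_j|\lesssim\sqrt\tau$. By (\ref{sep}), $|c_j|\,|\Pi_t\ell_j|\lesssim\sqrt\tau$ for $j\ne i$, and so
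\[X\Pi_t=c_i\,\ell_i(\Pi_t\ell_i)^T+O^*(\sqrt\tau).\]
Also $|(X'-tX)u_i|\lesssim\tau$ by (\ref{pencil}), so $|u_i-\Pi_tu_i|\lesssim\sqrt\tau$ by (\ref{kers}). Therefore $\langle\Pi_t\ell_i,u_i\rangle=1+O^*(\sqrt\tau)$ and $|\Pi_t\ell_i|\gtrsim1$. It follows that
\begin{equation}\label{found}
p_t=\pm\ell_i/|\ell_i|+O^*(\sqrt\tau).
\end{equation}

\medskip\noindent\emph{Removing false candidates.} Keep a recorded vector $p$ only if $\dist(pp^T,\cX)\le\tau^{1/3}$ and the affine function $p$ has gradient of norm at least $1/(4K)$. The vectors (\ref{found}) pass both tests, by (\ref{inX}) and because $|\ell_i|\le2K$.

Let $p=\sum_{j=0}^n\pi_j\ell_j$ be any unit vector that passes. By (\ref{diag}), $|\pi_j\pi_l|\lesssim\tau^{1/3}$ for $j\ne l$, and $\pi_j^2\lesssim\tau^{1/3}$ for $j>k$. On the other hand $\max_j|\pi_j|\gtrsim1$. Hence $p=\pm\ell_j/|\ell_j|+O^*(\tau^{1/3})$ for some $j\le k$, and the second test excludes $j=0$. This argument does not depend on the choice of $X$ and $X'$.

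Rescale the remaining functions to have unit gradient. Each is then within $O^*(\tau^{1/3})$, hence within $1/(10K)$, of some $\pm\ell_j$. As $|\ell_j\pm\ell_l|\ge1/K$ for $j\ne l$, we can recognize the functions with the same index $j$ and return one from each group.
\end{proof}

\subsection{The Gaussian weight}

\begin{corollary}\label{gauss}
Let $\rho$ be the standard Gaussian density, and suppose that we observe independent copies of $(x,z)$, where $x\sim\rho$, $|z|\le1$ and $\E[z\mid x]=f(x)$. With probability at least $1-1/K$, a sample of size $K^{O(1)}$ gives the moments to the accuracy required in Theorem \ref{main}.
\end{corollary}
\begin{proof}
Each moment is the expectation of $z\,h(x)$ for an explicit polynomial $h$ with $\E h^2\lesssim1$. Apply Chebyshev's inequality to the empirical means.
\end{proof}

Since $F$ is arbitrary, this recovers the visible units in the first layer of a threshold network of any depth, provided that this layer satisfies (\ref{bounds}).

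\subsection{Unknown exponential weights}

To compute $\y$ from samples one has to know $\rho$. This can be avoided when $\log\rho$ is a polynomial.

\begin{corollary}\label{unknown}
Let $\Sigma=0$, and let $\rho=e^q$ have finite moments of all orders, where $q$ is an unknown polynomial of degree at most $d$ whose non-constant coefficients are bounded by $K$. Then Theorem \ref{main} holds with the power moments $\int x^\alpha f\rho\,dx$ up to order $d(2d+8)$ as input, and with constants depending on $d$.
\end{corollary}
\begin{proof}
Now $\Lambda$ is defined, and (\ref{vanish}) holds, on every $\cA_r$. Replace $\cD$ by the space of operators $L=\langle V,\nabla\rangle+h$, where $V$ is an affine field and $h$ is a polynomial of degree at most $d$. Let $T_L$ be the matrix of $\langle V,\nabla\rangle$ on affine functions. The operator $\tilde L=\rho^{-1}L\rho$ has the same form and the same $V$. Replace $\M(\y)L$ by the vector of the numbers
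\[\int f\rho\,L^\dagger x^\alpha\,dx=\Lambda(x^\alpha\tilde L),\qquad\deg x^\alpha\le d(2d+7),\]
which is computed from the input. The kernel contains $\rho E_j\rho^{-1}$ for all $j$, and $\rho D_j\rho^{-1}$ for $j>k$. These operators have norm $\lesssim1$ and the matrices (\ref{TE}).

It remains to check Lemma \ref{converse}. Expand the zeroth order term of $\tilde L$ in monomials $\ell_1^{m_1}\cdots\ell_n^{m_n}$. The product of such a monomial with $f$ is a joint eigenvector of the $E_j$, with eigenvalues $m\in\N^n$. It is annihilated by $E_i$ if $m=0$, and by $H=\prod_{s=1}^d(E-s)$ otherwise. On the terms isolated in (\ref{iso1}) and (\ref{iso2}), $H$ acts as a nonzero integer. Inserting $H$ next to $E_i$ in those identities, we obtain $R\in\cA_{2d+7}$ with $|R|\lesssim1$ and $R\tilde Lf=U_{ij}D_if$. Thus
\[U_{ij}\,\omega_i=\Lambda(R\tilde L)=\int f\rho\,L^\dagger(\rho^{-1}R^\dagger\rho)\,dx.\]
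Here $\rho^{-1}R^\dagger\rho$ is a polynomial of degree at most $d(2d+7)$ with coefficients $\lesssim1$, and the lemma follows. The proof of Theorem \ref{main} uses no other property of the moment matrix.
\end{proof}

\section{Learning in polynomial time}

Theorem \ref{main} may miss the facets of small area. For a polyhedron under a log-concave measure we show that they can be discarded, so that no assumption on the facets is left.

\subsection{Intersections of halfspaces}

Let $\rho$ be a log-concave probability density such that
\begin{equation}\label{round}
|\E x|\le K,\qquad K^{-1}I\preceq\mathrm{Cov}(x)\preceq KI.
\end{equation}
We write $\rho(S)$ for the measure of a set $S$. We use Pr\'ekopa's theorem \cite{Pre}, that marginals and convolutions of log-concave functions are log-concave, and three estimates from \cite[Section 5]{LV}:
\begin{itemize}
\item a log-concave density on $\R$ with variance $1$ is bounded by $1$;
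\item a real log-concave variable $z$ with $\E z^2\le1$ satisfies $\Pr(|z|>t)\le e^{1-t}$;
\item an isotropic log-concave density on $\R^n$ is at least $e^{-cn}$ times its supremum on the ball $|w|\le1/9$, where $c$ is absolute.
\end{itemize}
The density $\rho$ need not be continuous, so we first construct a weight from it.

\begin{lemma}\label{minorant}
There is a log-concave weight $\rho_0\le\rho$ with $\int\rho_0\ge1-K^{-2}$ and the following property. If $\rho(x)>0$ and $\partial^\beta$ has order at most nine, then $\partial^\beta\rho_0(x)/\rho(x)$ has an unbiased estimator with second moment $\lesssim1$, computed from $2n+1$ values of any fixed multiple of $\rho$.
\end{lemma}
\begin{proof}
We first claim that $\|\rho(\cdot+u)-\rho\|_1\lesssim|u|$. By (\ref{round}) it suffices to treat isotropic $\rho$ and $0<|u|\le1/9$. For $|w|\le1/9$ and $0<s\le1/2$, log-concavity gives
\[g_w(x):=(1-s)^n\rho((1-s)x+sw)\ge e^{-(c+2)ns}\rho(x).\]
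Both $g_w$ and $\rho$ are probability densities, so $\|g_w-\rho\|_1\le2(c+2)ns$. Choose $|w|=1/9$ and $s\le9|u|$ with $u=sw/(1-s)$. Then $g_w=g_0(\cdot+u)$, and the triangle inequality proves the claim.

For $h>0$ let $\rho_1(x)$ be the minimum of the $2n$ numbers $\rho(x\pm nhe_r)$. Let $\phi$ be the probability density proportional to $\prod_r(1-w_r^2/h^2)_+^{20}$, and put $\rho_0=\rho_1*\phi$. All three functions are log-concave. The support of $\phi$ lies in the convex hull of the points $\pm nhe_r$, so $\rho_1(x-w)\le\rho(x)$ for $w$ in this support. Hence $\rho_0\le\rho$. By the claim, $\int\rho_0=\int\rho_1\ge1-K^{-2}$ for a suitable $h=K^{-O(1)}$. Finally, for $w\sim\phi$,
\[\frac{\partial^\beta\rho_0(x)}{\rho(x)}=\E\left[\frac{\rho_1(x-w)}{\rho(x)}\cdot\frac{\partial^\beta\phi(w)}{\phi(w)}\right].\]
The first factor is at most $1$, and the second has second moment $O(h^{-18})$. We also get $|\partial^\beta\rho_0|\lesssim\rho$, so $\rho_0$ is a weight.
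\end{proof}

\begin{thm}\label{learn}
Let $\rho$ be a log-concave density satisfying (\ref{round}). Assume that either
\begin{enumerate}
\item[(a)] $\rho$ can be evaluated up to a constant factor, or
\item[(b)] $\rho=e^q$, with $q$ an unknown polynomial of fixed degree whose non-constant coefficients are bounded by $K$.
\end{enumerate}
Let $S=\{\ell_1\ge0,\ldots,\ell_k\ge0\}$, with $\sigma\ge1/K$, $\rho(S)\ge1/K$ and arbitrary offsets. From samples of $\rho$ conditioned on $S$ one can compute in time $K^{O(1)}$ an intersection $\widehat S$ of at most $k$ halfspaces such that $\rho(S\triangle\widehat S)\le1/K$, with probability at least $0.9$.
\end{thm}
\begin{proof}
We may assume that $K$ exceeds a large constant. For a unit vector $a$,
\begin{equation}\label{tail}
\Pr\big(|\langle a,x\rangle|>K^2\big)\le e^{1-K/2}.
\end{equation}
So no offset is less than $-K^2$. Deleting the constraints with $b_j>K^2$ does not decrease $\sigma$. It changes the set, and the law of a sample of size $K^{O(1)}$, by at most $K^{O(1)}e^{-K/2}$ in measure and in total variation respectively. Hence we may assume that $|b_j|\le K^2$ for all $j$.

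Put $f=1_S/\rho(S)$ and $\delta=K^{-14}$. In case (a) use the weight $\rho_0$ of Lemma \ref{minorant}. Its moments are the expectations of $\pm\partial^\beta(x^\alpha\rho_0)/\rho$ under the law of the samples, so they have unbiased estimators of variance $\lesssim1$. In case (b) put $\rho_0=\rho$ and use the empirical power moments. Apply Theorem \ref{main} or Corollary \ref{unknown} with $1/\delta$ in place of $K$. With probability at least $0.98$ we obtain at most $k$ affine functions which include, up to sign, a $\delta$-approximation $p_i$ of every $\ell_i$ with $\omega_i\ge\delta$.

Let $J=\{j:\omega_j<\delta\}$, and let $S'$ be the intersection of the halfspaces with index outside $J$. Let $m(b)$ be the integral of $\rho_0$ over the polyhedron with normals $a_j$ and offsets $b$. By Pr\'ekopa's theorem $\log m$ is concave. At the true offsets we have $m\ge\rho(S)/2$ and $\partial m/\partial b_j=\rho(S)\,\omega_j$. Therefore
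\[m(b+2K^21_J)\le m(b)\exp(4K^2k\delta).\]
By (\ref{tail}), the polyhedron with offsets $b+2K^21_J$ contains $S'$ up to measure $ke^{1-K/2}$. Consequently
\[\rho(S'\setminus S)\le\|\rho-\rho_0\|_1+\big(e^{4K^2k\delta}-1\big)+ke^{1-K/2}\le2K^{-2}.\]

Draw $K^4$ new samples. Among the halfspaces $\{\pm p\ge0\}$, with $p$ in the list, keep those that contain all of these samples, and let $\widehat S$ be their intersection. Almost surely at most one sign is kept for each $p$. A halfspace that misses more than a fraction $K^{-3}$ of the measure of $S$ is kept with probability at most $e^{-K}$. So $\rho(S\setminus\widehat S)\le K^{-2}$, except with probability $2ke^{-K}$.

For $i\notin J$, the signs of $p_i$ and $\ell_i$ differ on a set of measure at most
\[\Pr\big(|\ell_i(x)|\le\sqrt\delta\big)+\Pr\big(|p_i(x)-\ell_i(x)|\ge\sqrt\delta\big)\le2\sqrt{K\delta}+9K^2\delta\le3K^{-13/2}.\]
As $\rho(S)\ge1/K$, the probability that a new sample falls in one of these sets is at most $3K^{-1/2}$. Otherwise all the halfspaces $\{p_i\ge0\}$, $i\notin J$, are kept, and
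\[\rho(\widehat S\setminus S)\le\rho(S'\setminus S)+3kK^{-13/2}\le3K^{-2}.\qedhere\]
\end{proof}

\begin{remark}
Case (b) includes a Gaussian of unknown mean and covariance, truncated to an unknown polyhedron. Suppose that $\rho(S)$ is bounded below by a constant. When $K$ is much larger than $N$, a sample of size $N$ truncated to $S$ is close in total variation to one truncated to $\widehat S$. So the algorithm of \cite{DGTZ} for a known truncation set then estimates the mean and covariance in polynomial time. The recent bound of \cite{Trunc} for $k$ unknown halfspaces is $n^{O(k)}/\varepsilon^2$, without a condition on the normals.
\end{remark}

\subsection{Labeled examples and perturbed normals}

\begin{corollary}\label{pac}
Let $\rho$ be the standard Gaussian density, or any isotropic log-concave density that can be evaluated. The following sets can be learned to error $\varepsilon$ from labeled examples, with probability at least $2/3$, by an intersection of at most $k$ halfspaces or by the empty set:
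\begin{enumerate}
\item[(i)] every intersection of $k\le n$ halfspaces with $\sigma\ge\sigma_0$, in time $\poly(n,1/\sigma_0,1/\varepsilon)$;
\item[(ii)] every intersection of $k\le n$ halfspaces in which each unit normal $a_i$ has been replaced by $a_i+sg_i$, with $0<s\le1$ and independent standard Gaussian vectors $g_i$, in time $\poly(n,1/s,1/\varepsilon)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Estimate $\rho(S)$ within $\varepsilon/4$. If the estimate is below $3\varepsilon/4$, return the empty set. Otherwise apply Theorem \ref{learn} to the positive examples, with $K=\max(n,1/\sigma_0,2/\varepsilon)$. This proves (i).

In (ii), condition on all normals but the $i$-th. Its distance to their span is at least the modulus of a Gaussian variable of variance $s^2$. So with probability at least $0.98$ all these distances exceed $s/(100n)$ and all normals have length at most $11n$. After normalization, $\sigma\ge s/(1100\,n^{5/2})$, and (i) applies.
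\end{proof}

\subsection{Regression under self-selection}

In the model of \cite{CDIZ} with unknown index, one observes a standard Gaussian vector $x$ together with
\[z=\max_{1\le i\le k}\big(\langle w_i,x\rangle+\xi_i\big),\]
where $\xi$ is centered Gaussian noise independent of $x$. The index attaining the maximum is hidden. The running times in \cite{CDIZ,GM,KMZ} all contain a term exponential in $k$. Those papers assume a pairwise separation of the $w_i$, which neither implies nor follows from the hypothesis below.

\begin{thm}\label{select}
Suppose that $k\le n$, that the matrix with rows $w_i$ has its singular values in $[1/K,K]$, and that each index attains the maximum with probability at least $1/K$. Let the covariance of $\xi$ be unknown, of norm at most $K$. Then the set $\{w_1,\ldots,w_k\}$ can be recovered within $1/K$ in time $K^{O(1)}$, with probability at least $0.9$.
\end{thm}
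\begin{proof}
Again let $K$ be large, and let $I=\{t:K^{-3}\le|t|\le K^3\}$. For $t\in I$ the function $\Pr(z\le t\mid x)$ has the form (\ref{f}), with
\[\ell_i(x)=\big(t-\langle w_i,x\rangle\big)/|w_i|.\]
Here $\sigma\ge K^{-2}$, $K^{-4}\le|b_i|\le K^4$ and $|\Sigma|\le K^3$. Moreover $\omega_i=|w_i|\,g_i(t)$, where $g_i$ is the density of $z$ restricted to the event that $i$ attains the maximum.

We have $\int g_i\ge1/K$, and $g_i$ is bounded by a centered Gaussian density with variance in $[K^{-2},2K^2]$. In particular $g_i\le K$. The integral of $g_i$ outside the set $I_i=\{t\in I:g_i(t)\ge K^{-5}\}$ is therefore at most $6K^{-2}$. So $I_i$ has length at least $1/(2K^2)$, and $\omega_i\ge K^{-6}$ for $t\in I_i$.

Draw $K^6$ thresholds uniformly from $I$. For each of them apply Corollary \ref{gauss} and Theorem \ref{main} to the labels $1_{z\le t}$, with fresh samples and with $K^{12}$ in place of $K$. With probability at least $0.9$ the moments are accurate in all runs, and every $\ell_i$ is found in some run. Dividing a returned function by its constant term gives $1-\langle w_j,\cdot\rangle$ for some $j$, with error at most $4K^{-7}$. Distinct $w_j$ are at least $1/K$ apart, so repetitions can be removed.
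\end{proof}

\section{Examples}

We end with a case that can be computed by hand, and one that shows where the method stops.

\begin{example}
Let $S=\{x\in\R^2:0\le x_2\le x_1\}$, with the standard Gaussian weight. Consider the columns of $\M(\y)$ indexed by
\[x_1\partial_1,\qquad x_2\partial_1,\qquad x_1\partial_2,\qquad x_2\partial_2.\]
The row indexed by $1$ has entries $\int_S(x_rx_s-\delta_{rs})\rho\,dx$, which are found in polar coordinates. The row indexed by $x_2$ is an integral over the boundary, to which only the edge $x_1=x_2$ contributes. Up to positive factors the two rows are
\[\left[\begin{array}{rrrr}1&1&1&-1\\1&1&-1&-1\end{array}\right].\]
Their kernel is spanned by
\[E_1=x_2(\partial_1+\partial_2),\qquad E_2=(x_1-x_2)\,\partial_1.\]
The operator $\lambda_1E_1+\lambda_2E_2$ multiplies $x_2$ by $\lambda_1$ and $x_1-x_2$ by $\lambda_2$. For $\lambda_1\ne\lambda_2$ its eigenvectors among the linear forms are the equations of the two edges.
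\end{example}

\begin{example}
Let $S$ be a triangle in $\R^2$, so that $k=3>n$. A field tangent to the three sides vanishes at the three vertices, and if it is affine it vanishes identically. Thus Lemma \ref{stokes} has no analogue here, and the linear independence of the normals cannot simply be dropped from our argument.
\end{example}

\begin{thebibliography}{99}
\bibitem{AGR} J. Anderson, N. Goyal, L. Rademacher, Efficient learning of simplices, COLT 2013.
\bibitem{Baum} E. Baum, A polynomial time algorithm that learns two hidden unit nets, Neural Computation 2 (1990).
\bibitem{BK} A. Blum, R. Kannan, Learning an intersection of a constant number of halfspaces over a uniform distribution, J. Comput. System Sci. 54 (1997).
\bibitem{BJL} F. Br\'ehard, M. Joldes, J.-B. Lasserre, On moment problems with holonomic functions, ISSAC 2019.
\bibitem{CDIZ} Y. Cherapanamjeri, C. Daskalakis, A. Ilyas, M. Zampetakis, What makes a good fisherman? Linear regression under self-selection bias, STOC 2023.
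\bibitem{DGTZ} C. Daskalakis, T. Gouleakis, C. Tzamos, M. Zampetakis, Efficient statistics, in high dimensions, from truncated samples, FOCS 2018.
\bibitem{DIKM} I. Diakonikolas, G. Iakovidis, D. Kane, M. Ma, Gaussian partitioning for reliable learning of multi-index models, arXiv:2611.05264.
\bibitem{DKM} I. Diakonikolas, D. Kane, M. Ma, Robust learning of multi-index models under logconcave distributions via weak partial learners, arXiv:2610.41961.
\bibitem{FJK} A. Frieze, M. Jerrum, R. Kannan, Learning linear transformations, FOCS 1996.
\bibitem{GM} J. Gaitonde, E. Mossel, Sample-efficient linear regression with self-selection bias, preprint, 2024.
\bibitem{GP} S. Goel, R. Panigrahy, Recovering the lowest layer of deep networks with high threshold activations, preprint, 2019.
\bibitem{JSA} M. Janzamin, H. Sedghi, A. Anandkumar, Beating the perils of non-convexity: guaranteed training of neural networks using tensor methods, preprint, 2015.
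\bibitem{KMZ} A. Kalavasis, A. Mehrotra, F. Zhou, Can SGD select good fishermen? Local convergence under self-selection biases and beyond, preprint, 2025.
\bibitem{Kayal} N. Kayal, Affine projections of polynomials, STOC 2012.
\bibitem{KLT} A. Klivans, P. Long, A. Tang, Baum's algorithm learns intersections of halfspaces with respect to log-concave distributions, RANDOM 2009.
\bibitem{KOS} A. Klivans, R. O'Donnell, R. Servedio, Learning geometric concepts via Gaussian surface area, FOCS 2008.
\bibitem{KT} T. Koyama, A. Takemura, Calculation of orthant probabilities by the holonomic gradient method, Japan J. Indust. Appl. Math. 32 (2015).
\bibitem{LP} J.-B. Lasserre, M. Putinar, Reconstruction of algebraic-exponential data from moments, arXiv:1401.6831.
\bibitem{LRA} S. Leurgans, R. Ross, R. Abel, A decomposition for three-way arrays, SIAM J. Matrix Anal. Appl. 14 (1993).
\bibitem{LV} L. Lov\'asz, S. Vempala, The geometry of logconcave functions and sampling algorithms, Random Structures Algorithms 30 (2007).
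\bibitem{PSW}L. Pesenti, L. Slot, M. Wiedmer, Agnostic learning in (almost) optimal time via Gaussian surface area, arXiv:2603.06027.
\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci. Math. (Szeged) 34 (1973).
\bibitem{ST} D. Spielman, S.-H. Teng, Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time, J. ACM 51 (2004).
\bibitem{V1} S. Vempala, Learning convex concepts from Gaussian distributions with PCA, FOCS 2010.
\bibitem{V2} S. Vempala, A random-sampling-based algorithm for learning intersections of halfspaces, J. ACM 57 (2010).
\bibitem{Trunc} A general approach to polynomial-time truncated learning via low-degree moments, arXiv:2612.08812.
\end{thebibliography}

\end{document}
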